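\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{thmJ}{Theorem \ref{thm J}}
\newtheorem*{thmSS}{Theorem \ref{thm SS}}
\newtheorem*{thmHecke}{Theorem \ref{thm Hecke}}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\g}{\mathfrak{g}^\vee}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\IC}{\mathrm{IC}}
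\newcommand{\Coh}{\mathrm{Coh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\sing}{SS}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Del}{Del}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{On singular support and the asymptotic Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Arinkin-Gaitsgory singular support of the coherent sheaf attached to any finitely generated representation of $p$-adic $\GL_n$, or of the principal block of a split group with connected centre. It is a union of the characteristic varieties that define Adams-Barbasch-Vogan packets. We deduce that the asymptotic Hecke algebra is the associated graded of the singular support filtration. In particular, a representation is tempered in the sense of geometric Langlands exactly when it extends to the lowest two-sided cell. We also show that Hecke translates of modules over the asymptotic algebra generate the singular support filtration of the whole spectral category. This answers a question of Dawydiak. By contrast, stalks of Hecke translates of the Whittaker sheaf need not extend to the asymptotic algebra.
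\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Two notions of temperedness}
Harmonic analysis calls a representation of a $p$-adic group tempered if it extends to the Schwartz algebra. Geometric Langlands calls an ind-coherent sheaf tempered if it is quasicoherent, and measures the failure of this by singular support \cite{AG}. In the categorical local Langlands correspondence \cite{FS} both notions apply to the same objects. Dawydiak \cite{Da} proposed Braverman-Kazhdan's asymptotic Hecke algebra \cite{BK} as the algebraic substitute for the Schwartz algebra. He asked \cite[\S 4.5]{Da} whether extension to it is related to the difference between quasicoherent and ind-coherent sheaves, and gave examples pointing in both directions. We determine the relation.

Let $G$ be a split reductive group with connected centre over a non-archimedean local field with residue cardinality $q$, and let $H$ be its Iwahori-Hecke algebra. We identify $\bar{\mathbb{Q}}_\ell$ with $\C$. Ben-Zvi-Chen-Helm-Nadler \cite{BZCHN1} construct a fully faithful functor
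\[
\sS\colon D^b(H)\to\Coh(X/G^\vee),\qquad X=\{(g,N)\in G^\vee\times\g\mid \Ad_gN=qN\}.
\]
The singular support $\sing(\Ff)$ of a coherent complex is a closed subset of
\[
\Sing(X)=\{(g,N,\xi)\mid \Ad_gN=qN,\ \Ad_g\xi=q^{-1}\xi,\ [N,\xi]=0\}.
\]
The nilpotent elements $N$ and $\xi$ play the roles of Deligne's and Arthur's $\mathrm{SL}_2$. Write $\Del(\Ff)$ and $\Art(\Ff)$ for the closures of the sets of $N$ and of $\xi$ occurring in $\sing(\Ff)$. Then $\Ff$ is tempered, \textit{i.e.} perfect, if and only if $\Art(\Ff)\subset\{0\}$.

The asymptotic algebra $J=\bigoplus_\OO J_\OO$ has one summand for each nilpotent orbit $\OO\subset\g$, and its simple modules are the standard modules. It lies between $H$ and the Schwartz algebra. So does its image $J^\vee$ under $f(g)\mapsto f(g^{-1})$, whose simple modules are the contragredients of standard modules. Write $\OO(L)$ for the monodromy of the $L$-parameter of a simple module $L$.

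\begin{thmJ}
Let $\Omega$ be a closed union of nilpotent orbits and $M\in D^b(H)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Art(\sS M)\subset\Omega$;
\item[(ii)] $\Ext^*_H(L,M)=0$ for every simple $L$ with $\OO(L)\not\subset\Omega$;
\item[(iii)] $M$ is a finite iterated extension of objects of $D^b(J^\vee_\OO)$ with $\OO\subset\Omega$.
\end{enumerate}
The graded piece at $\OO$ of the resulting filtration of $D^b(H)$ is $D^b(J_\OO^\vee)$. In particular, $\sS M$ is perfect if and only if $M$ extends to $J_0^\vee$. The equivalence and the description of the graded pieces also hold with $\Del$, $\Ext^*_H(M,L)$ and $J$ in place of $\Art$, $\Ext^*_H(L,M)$ and $J^\vee$.
\end{thmJ}

Thus singular support alone recovers the derived category of the asymptotic algebra, with no reference to the absolute value on $\C$ or to the Kazhdan-Lusztig basis.

\subsection{Characteristic varieties}
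We obtain Theorem \ref{thm J} from an exact formula. For semisimple $s$, let $V=\ker(\Ad_s-q)$ be the Vogan variety. The fibre of $\Sing(X)$ over $s$ is the union of the conormal bundles to the $Z_{G^\vee}(s)$-orbits in $V$. A simple module $L$ with central character $s$ corresponds to a simple perverse sheaf $\IC_L$ on $V$. Its characteristic variety $\Ch(L)\subset T^*V$ records the Adams-Barbasch-Vogan (ABV) packets containing $L$ \cite{CFMMX}.

\begin{thmSS}
For every $M\in D^b(H)$, the fibre of $\sing(\sS M)$ over $s$ is
\[
\bigcup_{L\,:\,\Ext^*_H(M,L)\neq0}\Ch(L),
\]
where $L$ runs over the simple modules with central character $s$.
\end{thmSS}

The main point is that no cancellation occurs among the terms of a minimal projective resolution of $M$. We prove this by showing that the Koszul dual of the coherent Springer sheaf is semisimple as a complex of $H$-modules (Proposition \ref{prop semisimple}).

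Our starting point is the principle, due to Ben-Zvi-Chen-Helm-Nadler \cite{BZCHN2}, that the coherent Springer sheaf is Koszul dual to the associated graded of the constructible one. Bertoloni Meli-Koshikawa \cite{BMK} have developed this comparison for arbitrary cuspidal supports, and they expect ABV packets to appear in the stalks of their eigensheaves. Lemmas \ref{lem local}--\ref{lem Hodge} are versions of the comparison, which we prove in the form we need. The idea that Aubert duality exchanges $N$ and $\xi$ comes from Evens-Mirkovi\'c \cite{EM} and Mirkovi\'c-Riche \cite{MR}. The statement about $\Del$ in Theorem \ref{thm J} is a counterpart of Bezrukavnikov's description of cells by supports \cite{Be}, and is close to results of Propp \cite{Pr}.

\subsection{Relation to Hecke operators}
On the spectral side, the Hecke operator $T_E$ of a representation $E$ of $G^\vee$ is $E\otimes-$. It does not preserve the image of $\sS$. This allows us to pass from representations to the whole category.

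\begin{thmHecke}
An object $\Ff\in\Coh(X/G^\vee)$ satisfies $\Art(\Ff)\subset\Omega$ if and only if it lies in the thick subcategory generated by the objects $E\otimes\sS(J_\OO^\vee)$, for $E$ a representation of $G^\vee$ and $\OO\subset\Omega$.
\end{thmHecke}

A different compatibility is asserted in \cite[\S 4.5]{Da}: that the neutral stalk of every Hecke translate of the Whittaker sheaf extends to the asymptotic algebra. We show in Proposition \ref{prop counter} that this fails for $\GL_4$.

All three theorems hold for every Bernstein block of $\GL_n$, as explained in Section \ref{sub Springer}. We do not treat the non-principal blocks of other groups. No proof uses $\mathrm{Bun}_G$. Reading the results as statements about sheaves on $\mathrm{Bun}_G$ requires the categorical equivalence, for whose status see \cite[\S 4.5]{Da}.

\section{Generalities on Hecke algebras, singular support, and Springer sheaves}

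\subsection{Affine Hecke algebras}
For a noetherian ring, $D^b$ denotes the bounded derived category of finitely generated left modules. The algebra $H$ has finite global dimension. It is free of finite rank over its centre $\Zz=\C[T^\vee]^W$, and $H\otimes_\Zz\mathrm{Frac}(\Zz)$ is central simple. As $G$ has connected centre, $\Zz$ is regular and semisimple elements of $G^\vee$ have connected centralizers.

For a simple module $L$, let $L_t$ be its generalized $\C[T^\vee]$-weight space at $t\in T^\vee$. Let $L^\vee$ be its contragredient and $L^{\mathrm{Au}}$ its Aubert dual. We use two facts.
\begin{enumerate}
\item[H1.] The functions $t\mapsto\dim L_t$ are linearly independent \cite[Thm. 5.5]{EM}, \cite[Thm. 17]{Ma}.
\item[H2.] We have $\dim((L^{\mathrm{Au}})^\vee)_{t^{-1}}=\dim L_t$ \cite{Au}. For $M\in D^b(H)$, the complex $\RHom_H(L^{\mathrm{Au}},M)$ is a shift of the dual of $\RHom_H(M,L)$ \cite{SchSt}, \cite{BBK}.
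\end{enumerate}

\subsection{The asymptotic Hecke algebra}
Let $\{C'_w\}$ be the Kazhdan-Lusztig basis. We index two-sided cells by nilpotent orbits, the lowest cell corresponding to $0$. For a closed union of orbits $\Omega$, let $I_\Omega$ be the span of the $C'_w$ in the corresponding cells. It is a two-sided ideal \cite{Be}. Put $\partial\OO=\bar\OO\setminus\OO$ and $H_\OO=I_{\bar\OO}/I_{\partial\OO}$. Let $\phi_\OO\colon H\to J_\OO$ be Lusztig's homomorphism, and let $\iota\colon J_\OO\to H_\OO$ be the linear bijection $t_w\mapsto C'_w$. We recall the following from \cite{Lu1}; see also \cite{BK}, \cite{BKK}.
\begin{enumerate}
\item[J1.] We have $h\,\iota(x)=\iota(\phi_\OO(h)x)$. Via $\iota$, right multiplication by $H$ commutes with left multiplication by $J_\OO$.
\item[J2.] The subring $\phi_\OO(\Zz)$ is central in $J_\OO$, and $J_\OO$ is finite over it.
\item[J3.] A simple module $L$ satisfies $I_\Omega L\ne0$ if and only if $\OO(L)\subset\Omega$. The simple $J_\OO$-modules restrict to the standard modules whose Langlands quotient has monodromy $\OO$.
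\end{enumerate}
The anti-automorphism $\flat\colon T_w\mapsto T_{w^{-1}}$ preserves each $I_\Omega$, so $\OO(L^\vee)=\OO(L)$. Algebraically, $J_\OO^\vee$ is $J_\OO^{\mathrm{op}}$ equipped with the homomorphism $\phi_\OO\circ\flat$.

The next lemma is a stratification statement of the kind proved in type $A$ by Koenig-Xi \cite{KX}.

\begin{lem}\label{lem cells}
\begin{enumerate}
\item[(a)] Restriction from $J_\OO$, or from $J_\OO^\vee$, to $H$ is fully faithful on unbounded derived categories.
\item[(b)] Let $\Dd_\Omega\subset D^b(H)$ consist of the $M$ with $\Ext^*_H(M,L)=0$ whenever $\OO(L)\not\subset\Omega$. Then $\Dd_\Omega$ consists of the finite iterated extensions of objects of $D^b(J_\OO)$ with $\OO\subset\Omega$. Moreover $D^b(J_\OO)\simeq\Dd_{\bar\OO}/\Dd_{\partial\OO}$.
\item[(c)] Statement (b) also holds with $\Ext^*_H(L,M)$ and $J^\vee_\OO$.
\end{enumerate}
\end{lem}
\begin{proof}
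Let $\Omega'$ be closed, not containing $\OO$, and such that $\Omega'\cup\OO$ is closed. Then $H_\OO$ is an ideal of $\bar H=H/I_{\Omega'}$, and $\phi=\phi_\OO$ factors through $\bar H$. By J1,
\[
\phi(\iota(x))=x\Psi,\qquad\text{where }\Psi=\iota^{-1}(\iota(1)^2).
\]
By J3, $\Psi$ kills no simple $J_\OO$-module. Hence $1=\sum_ia_i\Psi b_i$ for some $a_i,b_i\in J_\OO$. This has three consequences.

First, $H_\OO^2=\iota(J_\OO\Psi J_\OO)=H_\OO$. Second, consider the $H$-linear maps $J_\OO\to\bar H$, $x\mapsto\iota(xa_i)$, and $\bar H\to J_\OO$, $h\mapsto\phi(h)b_i$. Their composites sum to the identity, so $J_\OO\simeq H_\OO$ is a projective left $\bar H$-module. Third, an $H$-linear endomorphism $f$ of $J_\OO$ satisfies $f(x)=x\sum_ia_i\Psi f(b_i)$, so it is $J_\OO$-linear.

By the first two points, $\RHom_{\bar H}(H_\OO,-)$ vanishes on $\bar H/H_\OO$-modules. Hence $D(\bar H/H_\OO)\to D(\bar H)$ is fully faithful, and by induction so is every $D(H/I_\Omega)\to D(H)$. Taking $\Omega'=\partial\OO$ we get
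\[
\RHom_H(J_\OO,J_\OO)=J_\OO,\qquad \RHom_H(J_\OO,L)=0\ \text{ if }\OO(L)\not\subset\bar\OO.
\]
The first equality gives (a) for $J_\OO$, because $J_\OO$ is perfect over $H$. Full faithfulness is equivalent to $J_\OO\otimes^{\mathbf L}_HJ_\OO=J_\OO$, which is left-right symmetric, so (a) holds for $J^\vee_\OO$ too.

The second equality shows that $D^b(J_\OO)\subset\Dd_\Omega$ for $\OO\subset\Omega$. Conversely, let $M\in\Dd_\Omega$. Then $(H/I_\Omega)\otimes^{\mathbf L}_HM=0$, since otherwise its top cohomology would have a simple quotient. Thus $M=I_\Omega\otimes^{\mathbf L}_HM$ is an iterated extension of the $H_\OO\otimes^{\mathbf L}_HM$ with $\OO\subset\Omega$. These lie in $D^b(J_\OO)$ by J1. The same vanishing for $\Omega=\partial\OO$ gives $\RHom_H(\Dd_{\partial\OO},D^b(J_\OO))=0$, which identifies the quotient.

For (c), apply the anti-equivalence $\RHom_\Zz(-,\Zz)$ of $D^b(H)$, converting right modules to left modules by $\flat$. It sends $L$ to a shift of $L^\vee$. By J2 it exchanges $D^b(J_\OO)$ and $D^b(J_\OO^\vee)$.
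\end{proof}

\subsection{Singular support}
We write $\Coh$ for bounded coherent complexes. Singular support is local in the smooth topology, and a complex is perfect if and only if its singular support lies in the zero section \cite{AG}. In S1 and S3, $Z$ is the zero locus of a map from a smooth affine variety to a vector space $U$, and is of codimension $\dim U$.
\begin{enumerate}
\item[S1.] For coherent $\Ff$ and $\Gg$, the space $\Ext^*_Z(\Ff,\Gg)$ is a finitely generated module over $\C[Z]\otimes\Sym U$, with $U$ in degree $2$. The fibre of $\sing(\Ff)$ at $z$ is the support in $U^*$ of $\Ext_Z^*(\Ff,\C_z)$ \cite[\S\S 4--6]{AG}.
\item[S2.] Let $\pi\colon Z'\to Z$ be a proper map of quasi-smooth derived schemes, and let $\Ff$ be perfect on $Z'$. If $(z,\xi)\in\sing(\pi_*\Ff)$, then $\xi$ pulls back to zero at some point of $\pi^{-1}(z)\cap\mathrm{supp}(\Ff)$. Conversely, if $\Ff$ generates the perfect complexes and $\xi$ pulls back to zero at some point of $\pi^{-1}(z)$, then $(z,\xi)\in\sing(\pi_*\Ff)$ \cite[Prop. 7.1.3, Thm. 7.8.2]{AG}.
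\item[S3.] If $\sing(\Ff)\subset\sing(\Gg)$, then $\Ff$ lies in the thick subcategory of $\Coh(Z)$ generated by $\Gg$.
\end{enumerate}
Statement S3 is the classification of thick subcategories for complete intersections; see \cite{St}, \cite{LP}. It follows from the local-global principle \cite{BIK}, together with the theorem of \cite{CI} for exterior algebras applied to the derived fibres over the points of the ambient variety.

\subsection{The coherent Springer sheaf}\label{sub Springer}
Let $\tilde X$ classify triples $(g,N,B)$, where $B$ is a Borel subgroup of $G^\vee$, $g\in B$, $N$ lies in the nilradical $\mathfrak n_B$, and $\Ad_gN=qN$. The equation takes values in $\mathfrak n_B$ and is imposed in the derived sense. The coherent Springer sheaf $\Ss$ is the direct image of $\Oo_{\tilde X}$ on $X/G^\vee$. By \cite[Thm. 1.9]{BZCHN1},
\begin{equation}\label{eq BZCHN}
\RHom(\Ss,\Ss)=H^{\mathrm{op}},\qquad \sS M=\Ss\otimes^{\mathbf L}_HM,
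\end{equation}
and $\sS$ sends the antispherical module to $\Oo_X$. The functor $\sS$ is compatible with parabolic induction. In particular $\C[T^\vee]\subset H$ acts through the map $\tilde X\to B/[B,B]=T^\vee$. This fixes our normalization of the Bernstein subalgebra.

Everything below applies unchanged to a product of groups with different residue cardinalities $q_i$, if $q$ is read as $q_i$ on the $i$-th factor. This covers every block of $\GL_n$. Indeed, such a block is governed by a tensor product of Hecke algebras of types $\GL_{e_i}$. The corresponding component of the stack of parameters, and the functor $\sS$, are the products of those above \cite{BZCHN1}. The block of Braverman-Kazhdan's algebra is compatibly Morita equivalent to the tensor product of the rings $J$, by the theorem of Suzuki and Dawydiak \cite[\S 2.7]{Da}. Finally, the standard bundle of $\GL_n$ restricts on this component to a sum of copies of the standard bundles of all the $\GL_{e_i}$. So the Hecke operators of $\GL_n$ and of $\prod_i\GL_{e_i}$ generate the same thick subcategories.

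\subsection{Constructible Springer sheaves}\label{sub constructible}
Fix a semisimple $s\in T^\vee$. Put $K=Z_{G^\vee}(s)$, $\kk=\mathrm{Lie}\,K$, $V=\ker(\Ad_s-q)$ and $n=\dim V$. The group $K$ has finitely many orbits on $V$. An invariant form identifies $V^*$ with $\ker(\Ad_s-q^{-1})$.

The $K$-orbits of Borel subgroups $B\ni s$ are indexed by the image $t\in Ws$ of $s$ in $B/[B,B]$. For such a $B$ put
\[
B_t=B\cap K,\qquad V_t=\mathfrak n_B\cap V,\qquad \pi_t\colon\tilde V_t=K\times^{B_t}V_t\to V,\qquad d_t=\dim\tilde V_t,
\]
and let $\bS_t=\pi_{t*}\C[d_t]$. The graded algebra $A'=\bigoplus_{t,t'}\Ext^*_K(\bS_t,\bS_{t'})$ contains
\[
R=\bigoplus_tH_K^*(\tilde V_t)=\bigoplus_t\C[\mathfrak t^\vee]1_t.
\]
Let $\mm\subset\Zz$ be the maximal ideal of $s$, and $\hat\Zz$ the completion at $\mm$. Via $u\mapsto s\exp u$, this is also the completion of $\C[\kk]^K$ at $0$. A hat denotes base change to $\hat\Zz$ from either ring. The maps $x\mapsto t\exp x$ identify $\C[T^\vee]^\wedge$ with $\hat R$.

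By Kazhdan-Lusztig, Ginzburg and Lusztig, this identification extends to an isomorphism
\begin{equation}\label{eq Ginzburg}
\hat H^{\mathrm{op}}\simeq\hat A';
\end{equation}
see \cite[Ch. 8]{CG}, and \cite{Lu2}, \cite[\S 8]{Lu3}, \cite[\S 2]{So} for the completed form. Hence the simple modules $L$ with central character $s$ correspond to simple perverse sheaves $\IC_L$, with
\begin{equation}\label{eq decomposition}
\bS_t\simeq\bigoplus_{L,j}\IC_L[-j]\otimes L_t^j,\qquad \sum_j\dim L_t^j=\dim L_t,\qquad \dim L_t^j=\dim L_t^{-j}.
\end{equation}
We write $\CC(L)$ for the characteristic cycle of $\IC_L$, and $\Ch(L)$ for its support.

The various conventions for the Bernstein subalgebra differ by automorphisms and anti-automorphisms of $H$, so \eqref{eq Ginzburg} holds for each of them. A change of convention can twist $L\mapsto\IC_L$ by contragredients or by Aubert duality. We will see in Lemma \ref{lem algebra} that with our convention the generic module corresponds to the constant sheaf. So there is no Aubert twist, and $G^\vee\cdot\mathrm{supp}(\IC_L)=\overline{\OO(L)}$.

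\section{The singular support of a representation}

We keep the notation of Section \ref{sub constructible}.

\subsection{The graded local model}
Let $Y=\{(u,N)\in\kk\times V\mid[u,N]=0\}$. As there are finitely many orbits, $Y$ has dimension $\dim\kk$ and is a complete intersection. Scaling $u$ defines an \emph{internal} grading, in which linear functions on $\kk$ have degree $2$ and functions on $V$ have degree $0$. The shift $\langle j\rangle$ lowers internal degrees by $j$.

For a parabolic subgroup $Q\subset K$ and a $Q$-stable subspace $U\subset V$, let
\[
Y_{Q,U}=K\times^Q\{(u,N)\in\mathfrak q\times U\mid[u,N]=0\}.
\]
Here the equation takes values in $U$ and is imposed in the derived sense. Let $\Ss_{Q,U}$ be the direct image of the structure sheaf on $Y/K$, and put $\Ss_t=\Ss_{B_t,V_t}\langle d_t\rangle$.

Suppose that $V_t$ is stable under $Q\supset B_t$. Then $Y_{B_t,V_t}\to Y_{Q,V_t}$ is a base change of the Grothendieck-Springer map of the Levi quotient of $Q$. The direct image of $\Oo$ under that map is equivariantly free of rank $|W_Q|$. Hence
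\begin{equation}\label{eq GS}
\Ss_t\text{ is a direct sum of }|W_Q|\text{ internal shifts of }\Ss_{Q,V_t}.
\end{equation}

\begin{lem}\label{lem local}
The map $(u,N)\mapsto(s\exp u,N)$ induces an isomorphism $\hat Y/K\simeq\hat X/G^\vee$. It identifies $\bigoplus_t\hat\Ss_t$ with $\hat\Ss$, compatibly with $\hat R=\C[T^\vee]^\wedge$. On singular supports it preserves $\xi$ up to a scalar.
\end{lem}
\begin{proof}
By Luna's slice theorem, the map of adjoint quotient stacks $K/K\to G^\vee/G^\vee$ becomes an isomorphism after completing the rings of invariants at $s$. So does $u\mapsto s\exp u$. Indeed, in a faithful representation of $K$ the exponential and logarithm series converge in the modules of covariants, which are finite over $\hat\Zz$. Under these isomorphisms the Grothendieck-Springer space becomes $\coprod_tK\times^{B_t}\hat{\mathfrak b}_t$.

On the $s$-eigenspaces other than $V$, the operator $\Ad_{s\exp u}-q$ is invertible. So those components of $N$, and of the equation, may be discarded for both $X$ and $\tilde X$. On $V$ the operator is $\mathrm{ad}\,u$ times the invertible operator $q(e^{\mathrm{ad}\,u}-1)/\mathrm{ad}\,u$. The transpose of the latter acts by $q$ on any $\xi$ with $[u,\xi]=0$.
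\end{proof}

Let $P_L$ be the projective cover of $L$ over $\hat H$. We extend $\sS$ to perfect $\hat H$-modules by base change.

\begin{lem}\label{lem algebra}
There are graded objects $\Pp_L\in\Coh(Y/K)$ with $\hat\Pp_L\simeq\sS(P_L)$ and
\[
\Ss_t\simeq\bigoplus_{L,j}\Pp_L\langle-j\rangle\otimes L_t^j.
\]
The derived endomorphism algebra of $\bigoplus_L\Pp_L$ lies in cohomological degree $0$. With its internal grading it is $\bigoplus_{L,L'}\Ext_K^*(\IC_L,\IC_{L'})$. If $L$ is generic, then $\IC_L=\C_V[n]$.
\end{lem}
\begin{proof}
Let $A=\bigoplus_{t,t'}\RHom_{Y/K}(\Ss_t,\Ss_{t'})$. Its cohomology groups are finitely generated graded $\C[\kk]^K$-modules. By flat base change, Lemma \ref{lem local} and \eqref{eq BZCHN}, $A$ lies in cohomological degree $0$ and $\hat A\simeq\hat H^{\mathrm{op}}$. With \eqref{eq Ginzburg} we get an isomorphism $\hat A\simeq\hat A'$ which is the identity on $\hat R$. We show that it can be adjusted to respect the gradings.

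The algebras $A$ and $A'$ act, respectively, on the graded modules
\[
\Pi=\bigoplus_t\Hom_{Y/K}(\Oo_Y,\Ss_t),\qquad \Pi'=\bigoplus_t\Ext_K^*(\C_V,\bS_t).
\]
As $R$-modules, both are $R$ with $1_t$ placed in degree $-d_t$. This is clear for $\Pi'$. For $\Pi$, note that the central element $s\in K$ scales the linear functions on $V_t$, and the Koszul generators, by $q^{-1}$. So they do not contribute to invariants, and what remains is $R\Gamma(K\times^{B_t}\mathfrak b_t,\Oo)^K=\C[\mathfrak t^\vee]$.

Choose $t_1$ with $V_{t_1}=V$, by ordering the roots so that those with $|\alpha(s)|>1$ are positive. By \eqref{eq GS}, $\Ss_{t_1}$ is a sum of $|W_K|$ shifts of $\Oo_Y$. Likewise $\bS_{t_1}$ is a sum of $|W_K|$ shifts of $\C_V$. Therefore
\[
\hat\Pi^{\oplus|W_K|}\simeq\hat A1_{t_1}\simeq\hat A'1_{t_1}\simeq\hat\Pi'^{\oplus|W_K|},
\]
and $\hat\Pi\simeq\hat\Pi'$ by Krull-Schmidt. This isomorphism is $\hat R$-linear, so it is multiplication by a unit of $\hat R$. After conjugating $\hat A\simeq\hat A'$ by that unit, the two actions on $\hat R$ agree.

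These actions are faithful, because $\hat A$ is torsion-free and generically simple over $\hat\Zz$. Thus $A$ and $A'$ are graded submodules of $\End_{\C[\kk]^K}(R)$ with the same completion. Hence $A=A'$.

The idempotents giving \eqref{eq decomposition} now decompose $\Ss_t$ as claimed. For $t=t_1$ they match $\C_V$ with $\Oo_Y$. Since $\Oo_X$ is the image of the antispherical module, the corresponding $L$ is the generic one.
\end{proof}

\subsection{Koszul duality and Hodge modules}
View $V=\{0\}\times V$ as a closed subvariety of $Y$. For $\Ff$ on $Y/K$ or $\hat Y/K$, forget the equivariance and put
\[
\Phi(\Ff)=\RHom(\Ff,\Oo_V).
\]
We have $\Phi(\hat\Ff)=\Phi(\Ff)$. By S1, $H^*\Phi(\Ff)$ is a finitely generated module over $\C[V]\otimes\Sym V=\C[T^*V]$. The skyscraper at a point of $V$ is a Koszul complex on $\Oo_V$. So S1 and Nakayama's lemma give
\begin{equation}\label{eq support}
\mathrm{supp}\,H^*\Phi(\Ff)=\sing(\Ff)\cap\{u=0\}.
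\end{equation}

For graded $\Ff$, define the \emph{total degree} to be the sum of the cohomological and internal degrees. Write $H^{[k]}$ for cohomology in total degree $k$. The generators of $\Sym V$ have cohomological degree $2$ and internal degree $-2$, so each $H^{[k]}\Phi(\Ff)$ is a $\C[T^*V]$-module.

Let $\mathcal M_t^i$ be the filtered right $\Dd$-module underlying the Hodge module ${}^pH^i(\bS_t)$.

\begin{lem}\label{lem Hodge}
We have $H^{[n+i]}\Phi(\Ss_t)\simeq\mathrm{gr}^F\mathcal M_t^i$ as $\C[T^*V]$-modules.
\end{lem}
\begin{proof}
Drop the subscript $t$. The derived fibre of $Y_{B_t,V_t}$ over $u=0$ is the relative spectrum, over $\tilde V$, of the symmetric algebra of a complex of vector bundles
\[
\kk^*\oplus V_t^*\to\mathfrak b_t^*
\]
in degrees $-1,0$. The differential is the transpose of $u\mapsto(u,[u,N])$. It is surjective with kernel $\Omega^1_{\tilde V}$. So the structure sheaf of this fibre is $\Omega_{\tilde V}:=\bigoplus_p\Omega^p_{\tilde V}[p]$, with $\Omega^p$ in internal degree $2p$.

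The same calculation, with $(K,V)$ in place of $(B_t,V_t)$, shows that the derived fibre of $Y$ has structure sheaf $\Omega_V$. It also shows that the map between the two fibres is given by pullback of forms. By adjunction and base change,
\[
\Phi(\Ss_t)=\RHom_{\Omega_V}\bigl(R\pi_*\Omega_{\tilde V}\langle d\rangle,\Oo_V\bigr).
\]
We compute this with the Koszul resolution for the exterior algebra $\Omega_V$. By Grothendieck duality, the $\Oo_V$-dual of $R\pi_*\Omega_{\tilde V}^{d-p}[d-p]$ is $R\pi_*\Omega^p_{\tilde V}[p-n]$, compatibly with multiplication by forms on $V$. Thus $\Phi(\Ss_t)$ is a regrading of
\begin{equation}\label{eq Laumon}
R\Gamma\Bigl(\tilde V,\ \bigl(\Omega^{d+\bullet}_{\tilde V}\otimes\Sym V,\ \textstyle\sum_j\pi^*dx_j\wedge\otimes\,\partial_j\bigr)\Bigr),
\end{equation}
where $x_j$ and $\partial_j$ are dual bases of $V^*$ and $V$.

Consider an $r$-cochain with values in $\Omega^p\otimes\Sym^kV$. In \eqref{eq Laumon} it has degree $i=r+p-d$. In $\Phi(\Ss_t)$ it has cohomological degree $r-p+n+2k$ and internal degree $2p-d-2k$. So its total degree is $n+i$.

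Finally, \eqref{eq Laumon} is Laumon's complex, the associated graded of the filtered direct image $\pi_+\omega_{\tilde V}$. As $\pi$ is projective, this direct image is strict by Saito's theorem \cite[Thm. 5.3.1]{Sa}. Hence the $i$-th cohomology of \eqref{eq Laumon} is $\mathrm{gr}^F\mathcal M^i_t$.
\end{proof}

\begin{lem}\label{lem pure}
The module $\mathcal C_L=H^*\Phi(\Pp_L)$ is concentrated in total degree $n$. Its support is $\Ch(L)$ and its cycle is $\CC(L)$.
\end{lem}
\begin{proof}
The associated graded of a Hodge module on $V$ is Cohen-Macaulay of dimension $n$ \cite[Lem. 5.1.13]{Sa}. By Lemmas \ref{lem algebra} and \ref{lem Hodge}, each $H^{[k]}\Phi(\Pp_L)$ is a direct summand of such a module. Hence its support is the support of its $n$-dimensional cycle. Let $c_L(v)=\sum_i[H^{[n+i]}\Phi(\Pp_L)]v^i$ be the generating polynomial of these cycles.

Put $m_{L,t}(v)=\sum_j\dim L_t^j\,v^j$, which is invariant under $v\mapsto v^{-1}$. The same two lemmas and \eqref{eq decomposition} give
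\[
\sum_Lc_L(v)\,m_{L,t}(v)=\sum_L\CC(L)\,m_{L,t}(v)\qquad\text{for all }t.
\]
By H1, the vectors $(m_{L,t}(v))_t$ are linearly independent at $v=1$, and hence over $\mathbb Q(v)$. Therefore $c_L(v)=\CC(L)$.
\end{proof}

\subsection{Semisimplicity and the formula}
Let $\Gamma=\End(\bigoplus_L\Pp_L)^{\mathrm{op}}$. By Lemma \ref{lem algebra} it is non-negatively graded with $\Gamma^0=\prod_L\C$, and $\hat\Gamma$ is Morita equivalent to $\hat H$. We use the same letters for corresponding modules. As $\bigoplus_L\Pp_L$ has no derived endomorphisms outside degree $0$, the complex $\mathcal E=\Phi(\bigoplus_L\Pp_L)$ is an object of the derived category of graded $\Gamma$-modules.

\begin{prop}\label{prop semisimple}
In this derived category, $\mathcal E\simeq\bigoplus_LL\otimes\mathcal C_L$, where $\mathcal C_L$ is regarded as a bigraded vector space.
\end{prop}
\begin{proof}
Represent $\mathcal E$ by a complex of graded modules, and let $\mathcal E^{[k]}$ be its part of total degree $k$. Both the differential and $\Gamma^{>0}$ strictly raise total degree. As $\Gamma^0$ is semisimple, there is a decomposition of bigraded $\Gamma^0$-modules
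\[
\mathcal E^{[n]}=\mathcal E_1\oplus\mathcal E_2\oplus\mathcal E_3,
\]
where $\mathcal E_1$ consists of the boundaries and $\mathcal E_1\oplus\mathcal E_2$ of the cycles. Then
\[
\mathcal E'=\mathcal E_2\oplus\mathcal E_3\oplus\bigoplus_{k>n}\mathcal E^{[k]}
\qquad\text{and}\qquad
\mathcal E''=\mathcal E_3\oplus\bigoplus_{k>n}\mathcal E^{[k]}
\]
are subcomplexes of $\Gamma$-modules. By Lemma \ref{lem pure}, $\mathcal E'\to\mathcal E$ is a quasi-isomorphism and $\mathcal E''$ is acyclic. On the quotient $\mathcal E'/\mathcal E''=\mathcal E_2$, both the differential and $\Gamma^{>0}$ act by zero.
\end{proof}

\begin{theorem}\label{thm SS}
Let $M\in D^b(H)$.
\begin{enumerate}
\item[(a)] For semisimple $s$, the fibre of $\sing(\sS M)$ over $s$ is the union of the $\Ch(L)$, over the simple $L$ with central character $s$ and $\Ext^*_H(M,L)\neq0$. More precisely, $H^*\Phi(\sS\hat M)$ has cycle
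\[
\sum_L\dim\Ext^*_H(M,L)\cdot\CC(L).
\]
\item[(b)] If $(g,N,\xi)\in\sing(\sS M)$ and $s$ is the semisimple part of $g$, then $(s,N,\xi)\in\sing(\sS M)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Represent $\hat M$ by a minimal bounded complex $M^\bullet$ of finitely generated projective $\hat\Gamma$-modules. Then $\Hom(M^\bullet,L)$ has zero differential and equals $\Ext^*_H(M,L)$.

The cohomology of $\mathcal E$ is killed by $\mm$. So $\mathcal E=\hat\Gamma\otimes_\Gamma\mathcal E$ in the derived category, and Proposition \ref{prop semisimple} also holds over $\hat\Gamma$. We have $\Phi(\sS\hat M)=\Hom_{\hat\Gamma}(M^\bullet,\mathcal E)$. The stupid filtration of $M^\bullet$ gives a spectral sequence
\[
E_1=\bigoplus_L\Hom(M^\bullet,L)\otimes\mathcal C_L\ \Longrightarrow\ H^*\Phi(\sS\hat M).
\]
It is a spectral sequence of $\C[T^*V]$-modules, because this ring acts on $H^*\Phi$ by natural transformations. As a spectral sequence of vector spaces, it depends only on $M^\bullet$ and on the class of $\mathcal E$ in $D(\hat\Gamma)$. By Proposition \ref{prop semisimple} and minimality, all its differentials vanish.

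Thus $H^*\Phi(\sS\hat M)$ has a finite filtration with associated graded $\bigoplus_L\Ext_H^*(M,L)\otimes\mathcal C_L$. Now (a) follows from \eqref{eq support} and Lemmas \ref{lem local} and \ref{lem pure}.

For (b), write $g=s\exp u$ with $u$ nilpotent. Then $(u,N,\xi)\in\sing(\Pp_L)$ for some $L$ whose projective cover occurs in $M^\bullet$. As $\Pp_L$ is graded, its singular support is stable under scaling $u$. Being closed, it contains $(0,N,\xi)$. So $(N,\xi)\in\Ch(L)$, and we conclude by (a).
\end{proof}

\begin{ex}
Let $G=\mathrm{PGL}_2$ and let $s$ be the central character of the Steinberg module $\mathrm{St}$. Then $Y=\{uN=0\}\subset\C^2$. Up to shift, $\Pp_{\mathrm{St}}=\Oo$ and $\Pp_{\mathrm{triv}}=\Oo/N$. We have $\mathcal C_{\mathrm{St}}=\C[N]$ and $\mathcal C_{\mathrm{triv}}=\C[\xi]$. The resolution $0\to P_{\mathrm{triv}}\to P_{\mathrm{St}}\to\mathrm{St}\to0$ gives $\sS(\mathrm{St})=\Oo/u$. Directly, $\Ext_Y^*(\Oo/u,\Oo/u)=\C[N,\xi]/(N\xi)$, as the theorem predicts.
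\end{ex}

\section{$J$-modules and the singular support filtration}

\subsection{The filtration on representations}

\begin{theorem}\label{thm J}
Let $\Omega$ be a closed union of nilpotent orbits and $M\in D^b(H)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Art(\sS M)\subset\Omega$;
\item[(ii)] $\Ext^*_H(L,M)=0$ for every simple $L$ with $\OO(L)\not\subset\Omega$;
\item[(iii)] $M$ is a finite iterated extension of objects of $D^b(J^\vee_\OO)$ with $\OO\subset\Omega$.
\end{enumerate}
Restriction induces an equivalence
\[
D^b(J_\OO^\vee)\simeq\{M\mid\Art(\sS M)\subset\bar\OO\}\big/\{M\mid\Art(\sS M)\subset\partial\OO\}.
\]
All of this also holds with $\Del$, $\Ext^*_H(M,L)$ and $J$. In particular, $\sS M$ is perfect if and only if $M$ extends to $J_0^\vee$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm SS}, $\Del(\sS M)$ and $\Art(\sS M)$ are obtained by projecting the sets $\Ch(L)$ with $\Ext^*_H(M,L)\ne0$ to $V$ and to $V^*$, and taking closures of $G^\vee$-saturations. The projection of $\Ch(L)$ to $V$ is the support of $\IC_L$. So
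\[
\Del(\sS M)=\bigcup_{\Ext^*(M,L)\neq0}\overline{\OO(L)}.
\]

The sheaf $\IC_L$ is conic. So the projection of $\Ch(L)$ to $V^*$ is the support of its Fourier transform \cite[Thm. 5.5.5]{KS}. We identify this transform as in \cite{EM}. The space $V^*$ is the Vogan variety of $s^{-1}$, and $V_t^\perp=\mathfrak n_B\cap V^*$. So the Fourier transform of $\bS_t$ is $\bS_{t^{-1}}$. Hence the transform of $\IC_L$ is $\IC_{L'}$ for a simple module $L'$ with $\dim L'_{t^{-1}}=\dim L_t$. By H1 and H2, $L'=(L^{\mathrm{Au}})^\vee$. Using H2 again,
\[
\Art(\sS M)=\bigcup_{\Ext^*(M,L)\neq0}\overline{\OO(L^{\mathrm{Au}})}=\bigcup_{\Ext^*(L,M)\neq0}\overline{\OO(L)}.
\]
This proves that (i) and (ii) are equivalent in both versions. The rest is Lemma \ref{lem cells}.
\end{proof}

\subsection{The filtration on all coherent sheaves}
To pass to the whole category we need a lower bound for singular support at non-semisimple $g$ too.

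\begin{lem}\label{lem enough}
Let $(g,N,\xi)\in\Sing(X)$ with $\xi\in\OO$. There is a finite-dimensional module $M$ with $\Art(\sS M)\subset\bar\OO$ and $(g,N,\xi)\in\sing(\sS M)$.
\end{lem}
\begin{proof}
Write $g=s\exp u$ with $u$ nilpotent. Complete $\xi$ to an $\mathfrak{sl}_2$-triple whose semisimple element $h$ lies in $\kk$ and satisfies $[h,\xi]=2\xi$. Subscripts $\geq j$ will refer to the eigenvalues of $h$. Recall that the centralizer of $\xi$ lies in $\g_{\geq0}$, that $\g_{\geq2}\subset\bar\OO$, and that $\xi\in\Ad_x\g_{\geq2}$ only if $x$ lies in the parabolic subgroup with Lie algebra $\g_{\geq0}$.

Take a maximal torus of $K$ whose Lie algebra contains $h$. Choose a positive system refining the lexicographic order of the roots by
\[
\bigl(\tfrac12\alpha(h)+\log_q|\alpha(s)|,\ \alpha(h)\bigr).
\]
For the resulting $t$ we have $V_t=V_{\geq-1}$ and $V_t^\perp=V^*_{\geq2}$. Moreover $B_t$ lies in the parabolic subgroup $Q\subset K$ with Lie algebra $\kk_{\geq0}$, and $Q$ stabilizes $V_t$.

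Let $P$ be the projective $\hat H$-module with $\sS P=\hat\Ss_t$, and put $M=P/\mm P$. As $P$ is free over the regular ring $\hat\Zz$, the module $M$ is a Koszul complex on $P$. So $\Ext^*(M,L)\ne0$ only if $\IC_L$ occurs in $\bS_t$. In that case $\Ch(L)\subset K\cdot(V_t\times V_t^\perp)$. By Theorem \ref{thm SS}, $\Art(\sS M)\subset\bar\OO$.

The elements of $\mm$ vanish at $(u,N)$. By S1, $\sS M$ and $\Ss_t$ therefore have the same singular support over this point. By \eqref{eq GS}, it remains to show that $(u,N,\xi)\in\sing(\pi_*\Oo)$, where $\pi\colon Y_{Q,V_t}\to Y$.

At a point of $\pi^{-1}(u,N)$ lying over $xQ\in K/Q$, the pullback of $\xi$ is its restriction to $xV_t$. By the facts recalled above, this vanishes only if $xQ=Q$. There is a point $y$ over this coset, because $u$ and $N$ commute with $\xi$ and so lie in $\g_{\geq0}$. Thus $y$ is the unique point of the fibre at which $\xi$ pulls back to zero.

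Let $\mathcal L$ be the pullback of a very ample line bundle on $K/Q$. As $Y_{Q,V_t}$ is affine over $K/Q$, finitely many powers $\mathcal L^m$ with $m\ge0$ generate its perfect complexes. By S2, $(u,N,\xi)\in\sing(\pi_*\mathcal L^m)$ for some $m\geq0$. Choose a section $\Oo\to\mathcal L^m$ not vanishing at $y$. Its cone is perfect and vanishes near $y$. By S2 again, $(u,N,\xi)$ is not in the singular support of the direct image of the cone. Hence it lies in $\sing(\pi_*\Oo)$.
\end{proof}

\begin{theorem}\label{thm Hecke}
An object $\Ff\in\Coh(X/G^\vee)$ satisfies $\Art(\Ff)\subset\Omega$ if and only if it lies in the thick subcategory generated by the objects $E\otimes\sS(J_\OO^\vee)$, for $E$ a representation of $G^\vee$ and $\OO\subset\Omega$.
\end{theorem}
\begin{proof}
Let $\Gg=\bigoplus_{\OO\subset\Omega}\sS(J_\OO^\vee)$. By Theorem \ref{thm J}, $\Art(\Gg)\subset\Omega$. Tensoring with $E$ does not enlarge singular support, which gives one implication.

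For the other, we first note that $J^\vee_\OO$ generates $D^b(J_\OO^\vee)$ as a thick subcategory. Indeed, restriction to $H$ is fully faithful and preserves direct sums, so it reflects compactness, and every object of $D^b(H)$ is compact. Hence Theorem \ref{thm J} and Lemma \ref{lem enough} give
\[
\sing(\Gg)=\{(g,N,\xi)\in\Sing(X)\mid\xi\in\Omega\}.
\]
Suppose that $\Art(\Ff)\subset\Omega$, and let $p\colon X\to X/G^\vee$ be the quotient map. By S3, $p^*\Ff$ lies in the thick subcategory generated by $p^*\Gg$. Apply $p_*$ in ind-coherent sheaves. Then $\Ff\otimes\C[G^\vee]$ lies in the localizing subcategory generated by the $E\otimes\Gg$. Since $G^\vee$ is reductive, $\Ff$ is a direct summand of $\Ff\otimes\C[G^\vee]$. Since $\Ff$ is compact, it lies in the thick subcategory that these objects generate.
\end{proof}

Taking $\Omega$ to be the whole nilpotent cone, we see that the Hecke translates of $\Ss$ generate $\Coh(X/G^\vee)$.

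\section{Further applications}

\subsection{ABV packets and irreducible representations}
The ABV packet of a $K$-orbit $C\subset V$ contains $L$ exactly when $T^*_CV\subset\Ch(L)$ \cite{CFMMX}. Within the blocks we consider, these packets can now be read off from the functor $\sS$.

\begin{cor}
Let $L$ be a simple module with central character $s$.
\begin{enumerate}
\item[(a)] $L$ lies in the ABV packet of $C$ if and only if $\{s\}\times T_C^*V\subset\sing(\sS(P_L/\mm P_L))$.
\item[(b)] $\sS L$ is perfect if and only if $V=0$.
\item[(c)] If $L$ is tempered in the sense of harmonic analysis, then $\Del(\sS L)=\Art(\sS L)=\overline{\OO(L)}$.
\end{enumerate}
\end{cor}
\begin{proof}
For (a), the Koszul resolution shows that $\Ext^*(P_L/\mm P_L,L')\neq0$ exactly when $L'=L$. Now apply Theorem \ref{thm SS}.

For (b), suppose that $\sS L$ is perfect. As $\Hom(L,L)\neq0$, Theorem \ref{thm J} gives $\OO(L)=0$. So $\Ch(L)=\{0\}\times V^*$, and Theorem \ref{thm SS} gives $V=0$. Conversely, if $V=0$ then $Y$ is smooth.

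For (c), both $L$ and $L^\vee$ are standard modules. So $L$ extends to both $J_{\OO(L)}$ and $J^\vee_{\OO(L)}$. Now use Theorem \ref{thm J} and $\Hom(L,L)\ne0$.
\end{proof}

So an irreducible representation that is tempered in the classical sense is tempered in the geometric sense only when its monodromy vanishes.

\subsection{Hecke translates of the Whittaker sheaf}
In \cite[\S 4.5]{Da}, the principal block of the neutral stalk of $T_E$ applied to the Whittaker sheaf is computed as $\RHom(\Ss,E\otimes\Oo_X)$, and is asserted to extend to the asymptotic algebra. The argument treats $\sS M$, for a $J_\OO$-module $M$, as a direct image. Propp's theorem gives this only after projection to the subcategory generated by $\Ss$, and that projection does not commute with $E\otimes-$.

\begin{prop}\label{prop counter}
Let $G=\GL_4$ and $E=\g\otimes\g$. The $H$-module $M=\Hom(\Ss,E\otimes\Oo_X)$ extends neither to $J$ nor to $J^\vee$.
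\end{prop}
\begin{proof}
Take $s=\mathrm{diag}(1,q,q,q^2)$, so that $K=\GL_1\times\GL_2\times\GL_1$. Write $u=(x,U,y)$ and $N=(a,b)$, where $a$ is a column vector and $b$ is a row vector. The equations of $Y$ are $Ua=xa$ and $bU=yb$.

A subscript $0$ will denote the traceless part of a $2\times2$ matrix. The map $N\mapsto(ab)_0$ is equivariant with values in a twist $\tau$ of $\mathfrak{sl}_2$, and $\tau$ occurs in $E|_K$. So $M_\tau=\Hom(\hat\Ss,\tau\otimes\Oo)$ is a direct summand of $\hat M$.

\emph{Composition factors.} Let $V'$ be one of the subspaces $0$, $\{a=0\}$, $\{b=0\}$, and let $Y'=Y_{K,V'}$. Each $V'$ is some $V_t$. So by \eqref{eq GS}, $\Oo_{Y'}$ is a shift of $\Pp_L$, where $\IC_L$ is the constant sheaf on $V'$. The dualizing sheaves of the complete intersections $Y$ and $Y'$ are $K$-equivariantly trivial, and the two have the same dimension. Hence
\[
\Hom_{Y/K}(\Oo_{Y'},\tau\otimes\Oo)=(\C[Y']\otimes\tau)^K=0,
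\]
because the two factors $\GL_1$ force an equivariant map to $\tau$ to be linear in both $a$ and $b$. So these three $L$ are not subquotients of $M_\tau$. The two remaining orbits have $a,b\neq0$. Their monodromy is $(2,2)$ if $ba=0$, and $(3,1)$ otherwise.

\emph{A cyclic summand.} The $\hat\Zz$-module $\Theta=((\C[Y]\otimes\tau)^K)^\wedge$ equals $eM_\tau$, where the idempotent $e$ cuts out the summand $\Oo$ of $\hat\Ss$. By the first fundamental theorem of invariant theory and the equations of $Y$, it is generated by $(ab)_0$ and $(ba)U_0$. The polarized Cayley-Hamilton identity for $U$ and $ab$ gives
\[
(ba)U_0=(x+y-\tr U)(ab)_0.
\]
So $\Theta$ is cyclic, hence indecomposable. Its generator is non-zero wherever $a,b\ne0$. Therefore its support contains both of the germs
\[
\Sigma_{(2,2)}=\{U\text{ has eigenvalues }x,y\},\qquad
\Sigma_{(3,1)}=\{x=y\text{ is an eigenvalue of }U\}.
\]
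These are the germs at $s$ of the sets of central characters of simple modules with the indicated monodromy. Neither contains the other.

Now suppose that $M$ extends to $J$. Then $M=\bigoplus_\OO M_\OO$, with $M_\OO$ a $J_\OO$-module. Choose an indecomposable summand $M'$ of $M_\tau$ with $eM'=\Theta$. By Krull-Schmidt it is isomorphic to a summand of a single $\hat M_\OO$. By Lemma \ref{lem cells}(a) it is then a $J_\OO$-module. By J3, $M'/\mm M'$ has a composition factor with monodromy $\OO$, so $\OO$ is $(2,2)$ or $(3,1)$. But then $M'$, and hence $\Theta$, is supported on the single germ $\Sigma_\OO$. This is a contradiction. The same argument applies to $J^\vee$.
\end{proof}

\end{document}
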